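\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,fullpage,hyperref}
\newcommand{\ed}{\operatorname{ed}}
\newcommand{\rep}{\operatorname{rep}}
\newcommand{\load}{\operatorname{load}}
\newcommand{\cost}{\operatorname{cost}}
\newcommand{\poly}{\operatorname{poly}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\one}{\mathbf{1}}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{fact}[thm]{Fact}
\newtheorem{defn}[thm]{Definition}

\title{The Sketching Complexity of Edit Distance\\ in the Low-Distance Regime}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We show that the cost of embedding and sketching edit distance is governed by the distance between the strings rather than by their length. We construct a non-expanding map from strings of any length into $\ell_1$ that contracts a pair at edit distance $k$ by a factor of at most $2^{O(\sqrt{\log k\log\log k})}$. This gives constant-size sketches that tell distance $k$ from distance $k^{1+o(1)}$, where the best length-independent gap was $k$ versus $O(k^2)$. We also obtain sketches of $k^{1+o(1)}\log^5 n$ bits from which an optimal edit script can be recovered whenever two strings of length $n$ are within distance $k$. The best earlier sizes were $k^2\poly(\log n)$ and $k\cdot 2^{O(\sqrt{\log n\log\log n})}$.
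\end{abstract}

\section{Introduction}

The edit distance between two strings is the least number of insertions, deletions and substitutions that turn one into the other. It is the standard way to compare sequences in computational biology, text retrieval and file synchronization. In many of these uses the strings are very long and the pairs of interest are very close. One therefore wants guarantees in terms of the distance $k$, with little or no dependence on the length $n$.

For Hamming distance such guarantees are classical. A sketch of $O(1)$ bits tells distance $k$ from distance $2k$ \cite{KOR}, and $O(k\log n)$ bits suffice to list up to $k$ mismatches. For edit distance there are two incomparable lines of work. Ostrovsky and Rabani \cite{OR} embedded edit distance into $\ell_1$ with distortion $2^{O(\sqrt{\log n\log\log n})}$, and a recent preprint shows that this is optimal as a function of $n$ \cite{OAI}. Chakraborty, Goldenberg and Kouck\'y \cite{CGK} gave a randomized embedding that does not depend on $n$, but it may send distance $k$ to distance $\Theta(k^2)$. Charikar, Geri, Kim and Kuszmaul \cite{CGKK} showed that $n$ can be replaced by $\poly(k)$ in the first bound for a class of strings without long periodic substrings. To our knowledge, for general strings and $k\le 2^{\sqrt{\log n}}$, the quadratic gap has not been improved.

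Exact sketches show the same split. Here Alice holds $x$, Bob holds $y$, and each sends one message to a referee, who must find the edit distance if it is at most $k$. Belazzougui and Zhang \cite{BZ} gave the first sketches of size $\poly(k,\log n)$. The dependence on $k$ was reduced to cubic \cite{JNW} and then to quadratic \cite{KPS,BK}. Kouck\'y and Saks \cite{KS} made it linear, at the price of a factor $2^{O(\sqrt{\log n\log\log n})}$ inherited from \cite{OR}. That factor exceeds $k$ when $k\le 2^{\sqrt{\log n}}$.

In this paper we obtain the advantages of both lines at once. Our approach resembles an idea that Braverman, Charikar, Kuszmaul, Woodruff and Yang \cite{BCKWY} used for dynamic time warping. They collapse the runs of a string, record a few heavy runs separately, and pass the collapsed string to an existing edit-distance protocol. Randomly shifted grids make the collapse stable under perturbations. We collapse \emph{periodic} runs and pass the result to the embedding of \cite{OR}. The difficulty is that edit distance, unlike time warping, is sensitive to the exact length of every run.

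\subsection{Our Results}

Our main result is an embedding into $\ell_1$ whose distortion on a pair at distance $k$ is
\[
D(k)=2^{O(\sqrt{\log k\log\log k})},
\]
for every length and every alphabet (Theorem \ref{thm:embed}). It yields constant-size sketches for the gap $k$ versus $k^{1+o(1)}$ (Corollary \ref{cor:gap}). We then use it to build exact sketches of $k^{1+o(1)}\log^5 n$ bits (Theorem \ref{thm:exact}). For example, at $k=2^{\sqrt{\log n}}$ both the gap and the exact sketch size improve from quadratic in $k$ to almost linear.

Known lower bounds show that little room remains. By \cite{OAI}, the function $D$ is optimal up to the constant in its exponent. A counting argument shows that recovering an edit script takes $\Omega(k\log(n/k))$ bits. We do not know whether the $k^{o(1)}$ factor in the exact sketch is necessary. All of our bounds concern distortion and size, and we make no claims about running time. Table \ref{tab} summarizes the results.

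\begin{table}[htb]
\centering
\renewcommand{\arraystretch}{1.25}
\begin{tabular}{lll}
\hline\hline
Problem & Bound & Source\\
\hline
Gap for $O(1)$-bit sketches & $k$ vs.\ $O(k^2)$ & \cite{CGK}\\
 & $k$ vs.\ $k\cdot2^{O(\sqrt{\log n\log\log n})}$ & \cite{OR}\\
 & $k$ vs.\ $k\cdot2^{O(\sqrt{\log k\log\log k})}$ & Corollary \ref{cor:gap}\\
\hline
Size of exact sketches & $k^2\poly(\log n)$ & \cite{KPS,BK}\\
 & $k\cdot2^{O(\sqrt{\log n\log\log n})}$ & \cite{KS}\\
 & $k\cdot2^{O(\sqrt{\log k\log\log k})}\log^5 n$ & Theorem \ref{thm:exact}\\
\hline
\end{tabular}
\caption{Sketching edit distance on strings of length at most $n$. The exact bounds assume an alphabet of size $\poly(n)$.}\label{tab}
\end{table}

Section \ref{sec:prelim} fixes notation. Section \ref{sec:overview} states the theorems and explains the ideas behind them. Section \ref{sec:upper} contains the constructions, and Section \ref{sec:lower} records the lower bounds.

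\section{Preliminaries}\label{sec:prelim}

Throughout, $\Sigma$ is a finite alphabet and $\Sigma^{\le n}$ is the set of strings of length at most $n$. Positions start at $0$, and $x[a,b)$ is the substring at positions $a,\dots,b-1$. Hidden constants depend on none of $k$, $n$ and $\Sigma$.

\paragraph{Edit Distance}
An \emph{alignment} of $x$ and $y$ is a lattice path from $(0,0)$ to $(|x|,|y|)$ with steps $(1,0)$, $(0,1)$ and $(1,1)$. A diagonal step that reads equal letters is a \emph{match}, and every other step is an \emph{edit}. The least number of edits is $\ed(x,y)$. We write $\ed_k=\min(\ed,k)$, which is again a metric. A substring is \emph{copied} if consecutive matches pair it with a substring of the other string, its \emph{partner}.

We use the following facts without comment. If an alignment has $e$ edits, then each of its points $(a,b)$ has $|a-b|\le e$, and among any $e+1$ disjoint substrings of $x$ at least one is copied. Every part of an optimal alignment is optimal. Edit distance is subadditive under concatenation, and removing a common prefix or suffix does not change it.

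\paragraph{Periodicity}
Given the parameter $k$, we call a string \emph{periodic} if it has a period of at most $k$. The theorem of Fine and Wilf \cite{FW} has the following standard consequence.

\begin{fact}\label{fact:fw}
A periodic string has the same smallest period as each of its substrings of length at least $2k$. It is thus determined by its length, any such substring, and the location of that substring. If two periodic substrings of a string overlap in at least $2k$ letters, then their union is periodic.
\end{fact}

\paragraph{Embeddings and Sketches}
An \emph{$\ell_1$-metric} on a finite set is a function $\delta(x,y)=\|F(x)-F(y)\|_1$, where $F$ need not be injective. Sums and expectations of $\ell_1$-metrics are $\ell_1$-metrics. So are $\delta(f(x),f(y))$ and $\one[f(x)\ne f(y)]$, for any function $f$.

\begin{fact}\label{fact:hash}
For every $\ell_1$-metric $\delta$ and every $s>0$ there is a random function $h$ with $\Pr[h(x)\ne h(y)]=1-\exp(-\delta(x,y)/s)$. Hence $[\delta]_s:=s(1-\exp(-\delta/s))$ is an $\ell_1$-metric. It lies between $\min(\delta,s)/2$ and $\min(\delta,s)$.
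\end{fact}

To see this, cut each coordinate axis at the points of a Poisson process of rate $1/s$, and let $h(x)$ be the cell containing $F(x)$. We also need the following theorem.

\begin{thm}[\cite{OR}]\label{thm:or}
There is an $\ell_1$-metric $\delta$ on $\{0,1\}^m$ with $\ed\le\delta\le2^{O(\sqrt{\log m\log\log m})}\ed$.
\end{thm}

A \emph{sketch} is a function of one string and of public random bits. The referee sees the two sketches and the random bits, and must be correct with probability at least $2/3$ for each pair of strings.

\section{Technical Overview}\label{sec:overview}

We now state the main results and outline their proofs.

\paragraph{Upper Bounds:}
If $x$ and $y$ have length $\poly(k)$, then Theorem \ref{thm:or} already has the distortion we want. The task is to shorten each string without looking at the other.

\medskip\noindent{\it Cutting into Sparse Pieces.}
Wherever a string is not periodic, its content offers landmarks at which Alice and Bob can agree to cut. This is the principle behind the result of \cite{CGKK}. A version of it cuts any two close strings into corresponding pieces, each of which is periodic except at $\poly(k)$ places. Such a piece consists of a few \emph{defects} separated by periodic runs of unbounded length.

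\medskip\noindent{\it Collapsing Runs.}
Shortening a long run by the same number of periods in both strings preserves small edit distances. Kernelization algorithms, which see both strings, rely on this \cite{DGHKS}. It does not suffice, however, to replace each run of length $m$ by one of some bounded length $f(m)$. A single edit can split a run in two, so $f$ would have to be nearly additive. Instead we prepare $\poly(k)$ evenly spaced \emph{slots}, move the defects into slots in order, and fill the space between them with the periodic background. If Alice and Bob use compatible slots, the distance is preserved exactly.

\medskip\noindent{\it Weights and Heavy Blocks.}
The players cannot always agree, since one may have a defect that the other lacks. We therefore give each block of a randomly shifted grid a \emph{weight}, namely the number of edits needed to make it periodic, capped at $k$. The weights change by $O(1)$ per edit. A block of weight $w<k$ can be moved at cost $2w$ regardless of how far it moves, by erasing it and writing it elsewhere. Moving a heavy block, of weight $k$, may ruin the collapsed string, but in the metric $\ed_k$ this costs only $k$.

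\medskip\noindent{\it Choosing the Slots.}
We choose a block with probability proportional to its weight, put it in the middle slot, and recurse on both sides. This is a weighted treap \cite{SA}. Related constructions appear in the Ulam embedding of \cite{CGKK} and in history-independent list labeling \cite{BCFKKW}. The recursion has depth $O(\log k)$, so $\poly(k)$ slots are enough, and an edit displaces $O(\log k)$ weight in expectation. Summing over all scales $k$ gives the following.

\begin{thm}[Main Embedding]\label{thm:embed}
There is a constant $C_0$ for which the following holds, where $D(k)=2^{C_0\sqrt{\log k\log\log k}}$ for $k\ge4$ and $D(k)=D(4)$ for $k<4$. For all $\Sigma$ and $n$ there is a map $F:\Sigma^{\le n}\to\ell_1$ such that $\|F(x)-F(y)\|_1\le\ed(x,y)$ for all $x,y$, and
\[
\|F(x)-F(y)\|_1\ge k/D(k)\qquad\text{whenever }\ed(x,y)\ge k\ge1.
\]
\end{thm}

\begin{cor}[Gap Sketch]\label{cor:gap}
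Sketches of $O(1)$ bits distinguish $\ed(x,y)\le k$ from $\ed(x,y)\ge k\cdot2^{O(\sqrt{\log k\log\log k})}$, for strings of any length.
\end{cor}

\noindent{\it From the Embedding to Exact Sketches.}
Here we follow the architecture of Kouck\'y and Saks \cite{KS}, which builds on \cite{BK}. Each string is cut recursively into pieces with smaller and smaller grammars. Each grammar is tagged with a hash that tends to change only when the piece contains many edits. Such pieces are then revealed in full by sparse recovery. The architecture is theirs, and our new ingredient is the hash given by Theorem \ref{thm:embed}. Their theorem is stated for the embedding of \cite{OR}, so we give a complete proof of the version we need.

\begin{thm}[Exact Sketch]\label{thm:exact}
Let $1\le k\le n$ and $|\Sigma|\le\poly(n)$. There are sketches of $k\cdot2^{O(\sqrt{\log k\log\log k})}\log^5n$ bits from which the referee outputs an optimal edit script for $x,y\in\Sigma^{\le n}$ if $\ed(x,y)\le k$, and otherwise reports that $\ed(x,y)>k$.
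\end{thm}

\paragraph{Lower Bounds:}
Strings of length $k$ show that $D(k)$ is at least the $\ell_1$-distortion of edit distance at length $k$. Strings of Hamming weight $k$ show that an edit script requires $\Omega(k\log(n/k))$ bits.

\section{Upper Bounds}\label{sec:upper}

Subsection \ref{sec:short} treats short strings. Subsections \ref{sec:collapse} and \ref{sec:sparse} reduce strings with few defects to short strings. Subsection \ref{sec:general} reduces arbitrary strings to those with few defects and proves Theorem \ref{thm:embed}. Subsection \ref{sec:exact} proves Theorem \ref{thm:exact}.

\subsection{Short Strings}\label{sec:short}

We first extend Theorem \ref{thm:or} to general alphabets and unequal lengths.

\begin{lem}\label{lem:short}
For all $m$ and $k$ there is an $\ell_1$-metric $\delta_0$ on $\Sigma^{\le m}$ with $\ed_k\le\delta_0\le\Gamma\ed_k$, where $\Gamma=2^{O(\sqrt{\log m\log\log m})}$.
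\end{lem}
\begin{proof}
Pad each string to length $m$ with a new letter. This does not decrease $\ed$, and at most doubles it. Hash each letter to $b=\lceil\log(9m^2)\rceil$ random bits $a_1,\dots,a_b$, and encode it as $110\,a_10\,a_20\cdots a_b0$. Encoding multiplies $\ed$ by at most $2b+3$.

With probability at least $1/2$, the hash is injective on the letters of a given padded pair. In that case, consider an alignment of the encodings with $e$ edits. It copies at least $m-e$ codewords. Their partners are also codewords, because $11$ occurs only at the start of a codeword. So the padded strings are within distance $2e$. Apply Theorem \ref{thm:or} to the encodings, average over the hash, rescale, and truncate using Fact \ref{fact:hash}.
\end{proof}

\subsection{Collapsing Runs}\label{sec:collapse}

Until the end of Subsection \ref{sec:general}, fix $k\ge4$ and put
\[
L=8k^2,\qquad R=2k^2L,\qquad M=1000kRL.
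\]
A \emph{window} is a substring of length $L$, and it is \emph{rough} if it is not periodic. A string is \emph{sparse} if at most $R$ of its positions start a rough window. Define
\[
\rep(z)=\min\{\ed_k(z,z'):z'\text{ is periodic}\}.
\]
Note that $|\rep(z)-\rep(z')|\le\ed(z,z')$ for all $z,z'$.

\begin{lem}[Pumping]\label{lem:pump}
Suppose that $x[a,b)$ and $y[a,b)$ both have period $p$, and that $b-a\ge(k+1)p+2k$. Let $x^+$ and $y^+$ be obtained by lengthening these substrings by one period each. Then $\ed_k(x^+,y^+)=\ed_k(x,y)$.
\end{lem}
\begin{proof}
Suppose $\ed(x,y)\le k$. An optimal alignment copies some length-$p$ substring of $x[a+k,b-k)$, and its partner lies in $y[a,b)$. Duplicating both gives an alignment of $x^+$ and $y^+$ with the same number of edits. If $\ed(x^+,y^+)\le k$, the same argument finds a copied substring whose deletion from both strings gives $x$ and $y$. So the two distances are equal if either is at most $k$.
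\end{proof}

\begin{lem}[Repair]\label{lem:repair}
Let $z=\alpha u\beta$, where $\alpha$ and $\beta$ are periodic and have length at least $2k^2$, and $|u|\ge k$. If $\rep(z)<k$, then there is $u'$ such that $\alpha u'\beta$ is periodic and $\ed(u,u')=\rep(z)$.
\end{lem}
\begin{proof}
Optimally align $z$ with a nearest periodic string $z'$. The alignment copies a length-$2k$ substring of $\alpha$ and one of $\beta$. Extend or crop $z'$ periodically, so that it has as many letters as $z$ to the left of the first of these substrings and to the right of the second. Call the result $z''$. By Fact \ref{fact:fw}, these outer letters agree with those of $z$, so $\ed(z,z'')=\rep(z)$. In particular $|z''|\ge|\alpha|+|\beta|$. By Fact \ref{fact:fw} again, $z''$ begins with $\alpha$ and ends with $\beta$. Write $z''=\alpha u'\beta$.
\end{proof}

\paragraph{The Grid}
Choose $o$ uniformly from $\{0,\dots,M-1\}$. Put $\gamma_0=0$ and $\gamma_i=iM+o$ for $i\ge1$. The grid is \emph{safe} for $x$ if each $\gamma_i$ with $i\ge1$ is at distance more than $2L$ from $|x|$ and from the start of every rough window. For a sparse string it is unsafe with probability at most $(R+1)(4L+1)/M\le1/(100k)$.

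Let $x$ be sparse and the grid safe. The points $\gamma_1,\dots,\gamma_r$ that are smaller than $|x|$ cut $x$ into \emph{blocks} $B_0,\dots,B_r$, each shorter than $2M$. We call $B_1,\dots,B_{r-1}$ the \emph{inner} blocks. By Fact \ref{fact:fw}, for $1\le i\le r$ the \emph{zone} $x[\gamma_i-2L,\gamma_i+2L)$ is periodic. Let $p_i$ be its smallest period.

\begin{defn}
The \emph{signature} of $x$ is $(r,p_1,\dots,p_r)$. The \emph{weight} of an inner block $B_i$ is $w_i(x)=\rep(x[\gamma_i-L,\gamma_{i+1}+L))$. We set $w_i(x)=0$ for all other $i$.
\end{defn}

\begin{lem}[Weights Are Stable]\label{lem:weights}
Let $x$ and $y$ be sparse, and let the grid be safe for both.
\begin{enumerate}
\item[(a)] At most $R$ blocks of $x$ have positive weight.
\item[(b)] If $B_i$ is inner and $w_i(x)<k$, then $w_i(x)$ edits inside $B_i$ make $x[\gamma_i-2L,\gamma_{i+1}+2L)$ periodic. In particular $p_i=p_{i+1}$.
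\item[(c)] If $\ed(x,y)\le k$, then the signatures agree and $\|w(x)-w(y)\|_1\le2\ed(x,y)$.
\end{enumerate}
\end{lem}
\begin{proof}
If $w_i(x)>0$, then by Fact \ref{fact:fw} the substring defining $w_i(x)$ contains a rough window. By safety, this window starts inside $B_i$. This proves (a).

Next consider $\rep(x[\gamma_i-a,\gamma_{i+1}+b))$ for $a,b\in[L/2,2L]$. If it is less than $k$ for one choice of $(a,b)$, then Lemma \ref{lem:repair} attains it by editing only $B_i$. By Fact \ref{fact:fw}, the same edits work for every other choice. So the value is $w_i(x)$ for all such $a$ and $b$, and (b) follows.

For (c), fix an optimal alignment. The lengths differ by at most $k$, so safety gives the same $r$ for both strings. Some length-$2k$ substring of $x[\gamma_i-L,\gamma_i+L)$ is copied into the $i$-th zone of $y$, so the periods $p_i$ agree. For each inner block, take a part of the alignment that spans $x[\gamma_i-L,\gamma_{i+1}+L)$. It spans a substring of $y$ whose endpoints differ from these by at most $k$. By the previous paragraph, that substring has $\rep$ equal to $w_i(y)$. Hence $|w_i(x)-w_i(y)|$ is at most the number of edits in this part. Each edit lies in at most two of the parts.
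\end{proof}

\paragraph{The Collapsed String}
Let $H$ be an integer, fixed in the next subsection. A \emph{layout} for $x$ is a strictly increasing map $\pi:I\to\{1,\dots,2^H-1\}$, where $I$ is a set of indices of inner blocks that contains the support of $w(x)$. If $r=0$, put $x^\pi=x$. Otherwise set $\pi(0)=0$ and $\pi(r)=2^H$, and define positions $s_j$ as follows. Let $s_0=0$. For consecutive elements $i<j$ of $I\cup\{0,r\}$, let $s_j$ be the least integer with
\begin{equation}\label{eq:slot}
s_j\ge4M\pi(j)\qquad\text{and}\qquad s_j-\gamma_j\equiv s_i-\gamma_i\pmod{p_j}.
\end{equation}
The blocks between $B_i$ and $B_j$ have weight zero. So the \emph{stretch} $x[\gamma_{i+1}-2L,\gamma_j+2L)$ is periodic, with smallest period $p_j$. The \emph{collapsed string} $x^\pi$ is obtained by adding or removing whole periods in each stretch so that $B_j$ starts at $s_j$. The congruence in \eqref{eq:slot} makes this possible.

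In $x^\pi$, the blocks $B_i$ and $B_j$ are at least $M$ letters apart. Thus each inner block that is placed has the same $2L$ letters on either side as it had in $x$. Also $|x^\pi|\le8M2^H$.

\begin{lem}[Collapsing Preserves Distance]\label{lem:layout}
Let $x$ and $y$ be sparse, and let the grid be safe for both.
\begin{enumerate}
\item[(a)] The string $x^\pi$ depends only on the restriction of $\pi$ to the support of $w(x)$.
\item[(b)] If the signatures agree and $\pi$ is a layout for both strings, then $\ed_k(x^\pi,y^\pi)=\ed_k(x,y)$.
\item[(c)] Let $\pi,\pi'$ be layouts for $x$, and let $U$ be the set of $i$ with $w_i(x)>0$ and $\pi(i)\ne\pi'(i)$. Then $\ed_k(x^\pi,x^{\pi'})\le2\sum_{i\in U}w_i(x)$.
\end{enumerate}
\end{lem}
\begin{proof}
For (a), remove an index of weight zero from $I$. The two congruences in which it appears have the same modulus, so they combine into the congruence for its neighbors. No other $s_j$ changes, and the block itself was just a part of the periodic filling.

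For (b), the positions $s_j$ depend only on the signature and on $\pi$. Adjust the stretches of both strings from left to right, one period at a time. At every moment, the current stretch occupies the same positions in both strings and has length at least $4L$. So Lemma \ref{lem:pump} applies to every step.

For (c), we may assume by (a) that both layouts are defined exactly on the support of $w(x)$. We may also assume $w_i(x)<k$ for all $i\in U$, since otherwise the bound is trivial. Let $i<j$ be consecutive among the placed indices outside $U$, including $0$ and $r$. By Lemma \ref{lem:weights}(b), every congruence \eqref{eq:slot} between them has modulus $p_j$. Hence $s_j-\gamma_j\equiv s_i-\gamma_i\pmod{p_j}$ in both layouts. By induction, $s_j$ is the same in both.

Now apply the edits of Lemma \ref{lem:weights}(b) to every block in $U$, in both strings. Afterwards, the text between $B_i$ and $B_j$ is the periodic continuation of the end of $B_i$. It has the same length in both strings, since it had the same length before and the same edits were made. So the two edited strings are equal.
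\end{proof}

\subsection{Embedding Sparse Strings}\label{sec:sparse}

We next choose the layout. A vector $w$ of non-negative integers has the \emph{tokens} $(i,c)$ with $1\le c\le w_i$. For each depth $d=1,\dots,H$, take an independent public random order on all possible tokens. The layout $\pi_w$ is built recursively.

A call at depth $d$ receives an interval $Q$ of indices and an interval of $2^{H-d+1}-1$ slots. The first call receives all indices and all slots. If $w$ vanishes on $Q$, the call does nothing. Otherwise, let $(i,c)$ be the first token of $w$ with $i\in Q$, in the order for depth $d$. The call gives $i$ the middle slot. It then recurses on the indices below $i$ with the lower slots, and on the indices above $i$ with the upper slots. We say that $w$ \emph{overflows} if some index of positive weight has no slot after depth $H$.

\begin{lem}[Layouts Are Stable]\label{lem:treap}
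There is $H=O(\log k)$ such that any $w$ with $\|w\|_1\le2Rk$ overflows with probability at most $1/(100k)$. Moreover, if $w\le w^*$ coordinatewise, then the total $w$-weight of the indices on which $\pi_w$ and $\pi_{w^*}$ differ has expectation at most $H\|w^*-w\|_1$.
\end{lem}
\begin{proof}
Write $w(Q)=\sum_{i\in Q}w_i$. Follow an index $i$ of positive weight through the recursion. If a fraction $a$ of $w(Q)$ precedes $i$, then the expected fraction of $w(Q)$ in the next call containing $i$ is at most
\[
\int_0^a(1-u)\,du+\int_a^1u\,du\le\frac34 .
\]
So $i$ is left without a slot with probability at most $\|w\|_1(3/4)^H$. A union bound gives the first claim.

For the second claim, run the two recursions together. Consider a call on $Q$ that is common to both. With probability $(w^*(Q)-w(Q))/w^*(Q)$, the first token of $w^*$ is not a token of $w$. In this case charge $w(Q)$ and stop following the call. Otherwise both recursions choose the same index, and their next calls are common. The total charge bounds the weight of the indices that are placed differently. The expected charge of a call is at most $w^*(Q)-w(Q)$, and the calls at each depth have disjoint intervals.
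\end{proof}

\begin{prop}[Embedding for Sparse Strings]\label{prop:sparse}
On the sparse strings in $\Sigma^{\le n}$ there is an $\ell_1$-metric $\delta_1$ with $\ed_k\le\delta_1\le2^{O(\sqrt{\log k\log\log k})}\ed_k$.
\end{prop}
\begin{proof}
Choose the grid and the token orders at random. Let $\bar x=x^{\pi_{w(x)}}$, or let $\bar x$ be empty if $w(x)$ overflows. If the grid is unsafe for $x$, give $x$ a fixed default signature, zero weights, and an empty $\bar x$. Take $\delta_0$ and $\Gamma$ from Lemma \ref{lem:short} with $m=8M2^H=\poly(k)$. Define the random $\ell_1$-metric
\[
\delta(x,y)=k\cdot\one[\text{the signatures differ}]+\big[\|w(x)-w(y)\|_1\big]_k+\delta_0(\bar x,\bar y).
\]
It is always at most $3\Gamma k$. We show that $\Omega(\ed_k/H)\le\E\delta\le O(\Gamma H)\ed_k$. A multiple of $\E\delta$ then proves the proposition.

Fix $x\ne y$. Suppose the grid is safe for both strings and their signatures agree. Let $w^*$ be the coordinatewise maximum of $w(x)$ and $w(y)$. By Lemma \ref{lem:weights}(a), $\|w^*\|_1\le2Rk$. Let $\mu$ be the $w(x)$-weight on which $\pi_{w(x)}$ differs from $\pi_{w^*}$, plus the analogous quantity for $y$. By Lemma \ref{lem:treap}, over the token orders,
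\begin{equation}\label{eq:mu}
\E\mu\le H\|w(x)-w(y)\|_1.
\end{equation}
If none of $w(x),w(y),w^*$ overflows, then $\pi_{w^*}$ is a layout for both strings. Lemma \ref{lem:layout} and the triangle inequality then give
\begin{equation}\label{eq:close}
|\ed_k(\bar x,\bar y)-\ed_k(x,y)|\le2\mu.
\end{equation}

\paragraph{Upper bound.} We may assume $e=\ed(x,y)\le k$. An unsafe grid or an overflow has probability at most $1/k$, and so contributes at most $3\Gamma\le3\Gamma e$ to $\E\delta$. On a safe grid, Lemma \ref{lem:weights}(c) shows that the signatures agree and that $\|w(x)-w(y)\|_1\le2e$. By \eqref{eq:mu} and \eqref{eq:close}, the remaining contribution is at most $2e+\Gamma(e+4He)$.

\paragraph{Lower bound.} Let $e=\ed_k(x,y)$. Condition on a grid that is safe for both strings, which occurs with probability at least $1/2$. If the signatures differ, then $\delta\ge k$. If $\|w(x)-w(y)\|_1\ge e/(8H)$, then $\delta\ge e/(16H)$. Otherwise $\E\mu\le e/8$. By Markov's inequality, with probability at least $1/4$ we then have $\mu\le e/4$ and no overflow. In that event \eqref{eq:close} gives $\delta\ge e/2$.
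\end{proof}

\subsection{Embedding Arbitrary Strings}\label{sec:general}

We cut a string $x$ into \emph{pieces} $x_1,x_2,\dots$ from left to right. Let $q=1/(kL)$. For each $g\ge1$, choose a public offset $\sigma_g$ uniformly from $\{0,\dots,k-1\}$. Also \emph{$g$-mark} each pair (string of length $L$, integer) independently with probability $q$. Suppose that piece $g$ starts at $a$. It ends at the least $i>a$ such that $x[i,i+L)$ is a rough window and the pair
\begin{equation}\label{eq:feature}
\big(x[i,i+L),\ \lfloor(i-a+\sigma_g)/k\rfloor\big)
\end{equation}
is $g$-marked. If there is no such $i$, it ends at $|x|$, and all later pieces are empty.

\begin{lem}[Cuts Are Synchronized]\label{lem:cut}
Let $\ed(x,y)=e\ge1$. With probability at least $1-10e/k$, we have $\sum_g\ed(x_g,y_g)=e$, and $x_g$ and $y_g$ are both sparse whenever they differ.
\end{lem}
\begin{proof}
Two equal windows that start fewer than $k$ positions apart are periodic. So the pairs \eqref{eq:feature} examined for one piece are all distinct. Consequently, whatever the offsets are, each rough window at a positive position produces a cut independently with probability $q$. In particular, the set of cuts of $x$ is independent of the offsets.

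Fix an optimal alignment. Call a window \emph{clean} if it is copied and neither it nor its partner starts at $0$. At most $eL+2\le2eL$ windows of $x$ are not clean. So, except with probability $2e/k$, all the cuts $i_1<i_2<\cdots$ of $x$ start clean windows. Let their partners start at $j_1<j_2<\cdots$, and put $i_0=j_0=0$. The lengths $i_g-i_{g-1}$ and $j_g-j_{g-1}$ differ by at most the number of edits between these two points of the alignment. Hence, except with further probability $e/k$,
\[
\lfloor(i_g-i_{g-1}+\sigma_g)/k\rfloor=\lfloor(j_g-j_{g-1}+\sigma_g)/k\rfloor\quad\text{for all }g.
\]
Assume that these events hold for $x$, and that the symmetric events hold for $y$.

We claim that the cuts of $y$ are exactly the $j_g$. Suppose the first $g-1$ cuts of the two strings are partners. If $x$ has a $g$-th cut, then its partner gives the same $g$-marked pair in $y$. So $y$ has a $g$-th cut, at or before $j_g$. Symmetrically, if $y$ has a $g$-th cut, then $x$ has one, at or before its partner. The alignment is monotone, so the two cuts are partners. This proves the claim. All cuts thus lie on an optimal alignment, and the distances of the pieces sum to $e$.

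Finally, a pair of differing pieces contains an edit. Fix an edit, and consider the rough windows of $x$ that start before it, and those that start after it. On either side, the probability that there are $R/2$ of them at positive positions and the nearest $R/2$ produce no cut is at most $(1-q)^{R/2}\le\exp(-k)\le1/k$. If this happens on neither side, the piece of $x$ containing the edit is sparse. A union bound over edits, sides and strings adds $4e/k$ to the failure probability.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:embed}]
Extend $\delta_1$ from Proposition \ref{prop:sparse} to all of $\Sigma^{\le n}$ as follows. Treat every non-sparse string as the empty string, and add $k$ to the distance between any two distinct strings that are not both sparse. The result $\delta_2$ is an $\ell_1$-metric. It equals $\delta_1$ on sparse strings and is at least $\ed_k$ everywhere. Define
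\[
\delta^{(k)}(x,y)=2\,\E\Big[\sum_g\delta_2(x_g,y_g)\Big]_k,
\]
where the expectation is over the cuts. The inner sum is always at least $\ed_k(x,y)$, so $\delta^{(k)}\ge\ed_k$. If $\ed(x,y)=e\ge1$, then Lemma \ref{lem:cut} and Proposition \ref{prop:sparse} give
\[
\delta^{(k)}(x,y)\le2k\cdot\frac{10e}{k}+2^{O(\sqrt{\log k\log\log k})}e.
\]
Thus $\ed_k\le\delta^{(k)}\le\Gamma_k\ed$ for some $\Gamma_k=2^{O(\sqrt{\log k\log\log k})}$.

Let $F$ realize the $\ell_1$-metric $\sum_{s\ge2}\delta^{(2^s)}/(s^2\Gamma_{2^s})$. This is at most $\ed$, since $\sum_{s\ge2}s^{-2}<1$. If $\ed(x,y)\ge k$, take the least $s\ge2$ with $2^s\ge k$. The term for $s$ is at least $k/(s^2\Gamma_{2^s})$, which is at least $k/D(k)$ when $C_0$ is large enough.
\end{proof}

Applying Fact \ref{fact:hash} with $s=t/D(t)$ gives, for each $t\ge1$, a random function $h$ with
\begin{equation}\label{eq:lsh}
\Pr[h(x)\ne h(y)]\le\frac{D(t)\ed(x,y)}{t},\qquad\Pr[h(x)\ne h(y)]\ge0.6\ \text{ if }\ed(x,y)\ge t.
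\end{equation}

\begin{proof}[Proof of Corollary \ref{cor:gap}]
Choose $t=k\cdot2^{O(\sqrt{\log k\log\log k})}$ with $kD(t)/t\le0.1$. Hash the value of $h$ to one random bit, and repeat $O(1)$ times.
\end{proof}

\subsection{Exact Sketches}\label{sec:exact}

We now prove Theorem \ref{thm:exact}. Let $\lambda$ be a large enough multiple of $\log(n+1)$. In this subsection, \emph{with high probability} means with probability at least $1-n^{-c}/100$, for a constant $c$ of our choice. Put
\[
J=\lceil\log(k+1)\rceil,\qquad\tau_j=2^{J-j},\qquad T=C\lambda^2J^2,\qquad K=C\lambda J^2TD(k),
\]
where $C$ is a large constant. Note that $\tau_0>k\ge\tau_1$ and $\tau_J=1$. For $1\le j\le J$, let $h_j$ satisfy \eqref{eq:lsh} with $t=\tau_j$. We hash its values to $O(\lambda)$ bits, which keeps the second probability in \eqref{eq:lsh} above $1/2$. Let $\varphi(z)$ consist of the length of $z$ and an $O(\lambda)$-bit Karp--Rabin fingerprint of $z$ \cite{KR}. Any two of $\varphi(z)$, $\varphi(z')$ and $\varphi(zz')$ determine the third.

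\paragraph{Grammars}
We use a standard locally consistent parsing \cite{MSU,Jez}, with $\lambda$ rounds. An odd round replaces each maximal run of $m\ge2$ copies of a symbol $a$ by the symbol $a^m$. An even round colors all symbols left or right at random, and replaces each left symbol followed by a right symbol by a new symbol for the pair. A \emph{phrase} is an occurrence of a symbol in some round, together with the interval of the string that it covers.

Give the symbols random $O(\lambda)$-bit names. The grammar $G(z)$ is the set of rules defining the symbols in the parse of $z$, together with a marker that names the final symbol. The empty string has a marker of its own.

Every two rounds multiply the expected number of adjacent pairs by at most $3/4$. So with high probability every nonempty substring of $x$ and $y$ is parsed into one symbol. Also with high probability, the names used in these parses are distinct, and $\varphi$ is injective on these substrings. We fix a parsing, names and $\varphi$ with these properties.

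Given an alignment, call a phrase \emph{shared} if it is copied and its partner is a phrase with the same symbol.

\begin{lem}[Parsing Is Local]\label{lem:parse}
If $z$ and $z'$ have an alignment with $e$ edits, then $O(e\lambda^2)$ of their phrases are not shared. If $z'$ is a substring of $z$, then all but $O(\lambda^2)$ phrases of $z'$ are also phrases of $z$.
\end{lem}
\begin{proof}
The first claim is trivial for $e=0$, so let $e\ge1$. Each of the at most $e+1$ maximal copied substrings has a \emph{core}, which initially consists of all its letters. After a round, the new core consists of the phrases formed from the old core without using its first or last phrase. Whether two adjacent symbols are merged depends only on those two symbols, so all phrases in cores are shared.

A new phrase outside the cores contains either an old phrase outside the cores or an end of an old core. So in each string the number of phrases outside the cores starts at no more than $e$, and grows by at most $2(e+1)$ per round. Summing over the rounds proves the first claim. The second follows in the same way, using the single core $z'$.
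\end{proof}

\paragraph{The Tree}
The sketch consists of $\varphi(x)$ and of $O(J)$ independent \emph{trials}. We describe one trial for $x$. It builds a tree whose root, at level $0$, holds $x$. For each level $j<J$, \emph{sample} every symbol independently with probability $1/(T\tau_j)$. To split a node at level $j$, parse its string and cut at the start of every phrase whose symbol is sampled. The resulting substrings, of which the first may be empty, are the children $0,1,2,\dots$. A node is identified by its sequence of child numbers, and $x_v$ denotes the string at node $v$.

With high probability, every node $v$ at a level $j\ge1$ satisfies
\begin{equation}\label{eq:gsize}
|G(x_v)|\le g_j:=O(\lambda T\tau_j).
\end{equation}
Indeed, consider an interval of the parent's string. If phrases with more than $\lambda T\tau_{j-1}$ distinct symbols start in its interior, then it is left uncut with probability at most $\exp(-\lambda)$. Take a union bound over parents and intervals, and apply the second part of Lemma \ref{lem:parse}.

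Each node holds \emph{items} of $O(J\lambda)$ bits, which are divided among $J$ tables.
\begin{itemize}
\item A node $v$ at level $j\ge1$ holds the \emph{grammar item} $(v,h_j(x_v),\rho)$ for each $\rho\in G(x_v)$. These go in table $j$.
\item A node $u$ at level $j<J$ holds the \emph{index item} $(u,Q,\varphi(x_{u,Q}),\varphi(x_{u,Q'}))$ for each dyadic interval $Q\subseteq[0,2^{\lceil\log(n+1)\rceil})$ of size at least two that contains a child number of $u$. Here $Q'$ is the left half of $Q$, and $x_{u,Q}$ is the concatenation of the children numbered in $Q$. These go in table $j+1$.
\end{itemize}
The index items of $u$ for all $Q$ containing a child $c$ determine $\varphi$ of the concatenation of the children before $c$. Combining these values along the path to $v$ gives $\varphi$ of the prefix of $x$ that precedes $x_v$.

\paragraph{Storing a Table}
We use the hierarchical mismatch recovery of \cite{KS}. Every possible node at level $i$ has $\kappa_i=K\tau_i$ \emph{cells}. Using public randomness, each possible item points to a random cell of its node, and each cell of a non-root node points to a random cell of the parent. Following the pointers takes each item to a cell of the root, its \emph{bucket}.

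View items as residues modulo a prime of $\Theta(J\lambda)$ bits, and let $\chi$ be a public random function on these residues. Each bucket stores the sum of $(\iota,\chi(\iota))$ over its items $\iota$. We keep $\lambda$ independent copies of each table.

The referee subtracts Bob's buckets from Alice's. This cancels all items except those in the symmetric difference $\Delta_j$ of the two players' items for table $j$. If a bucket equals $\pm(\iota,\chi(\iota))$ for some $\iota$, he decodes $\iota$, and the sign tells him whose item it is. An item of $\Delta_j$ that is alone in its bucket is decoded. A false decoding requires a nontrivial linear relation among values of $\chi$, so with high probability none occurs.

For a node $u$ at level $i$, write $\kappa(u)=\kappa_i$ and define
\[
\load_j(u)=\#\{\text{items of $\Delta_j$ held by $u$}\}+\sum_{c\text{ a child of }u}\min(\kappa(c),\load_j(c)).
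\]

\begin{lem}[Isolation]\label{lem:route}
In one copy of table $j$, an item of $\Delta_j$ held by $v$ shares its bucket with another item of $\Delta_j$ with probability at most $\sum_u\load_j(u)/\kappa(u)$. The sum is over $v$ and its ancestors.
\end{lem}
\begin{proof}
By induction from the leaves, the items of $\Delta_j$ in the subtree of $c$ occupy at most $\min(\kappa(c),\load_j(c))$ cells of $c$. So they enter the cells of $u$ along at most $\load_j(u)$ pointers. If our item has met no other item before $u$, then its pointer is independent of the others. It agrees with one of them with probability at most $\load_j(u)/\kappa(u)$.
\end{proof}

The referee \emph{recovers} $x_v$ if the decoded items give him its marker, all its rules, and $\varphi$ of the prefix that precedes it. The same definition applies to $y_v$.

\begin{lem}[Every Edit Is Found]\label{lem:found}
Let $A$ be an optimal alignment of $x$ and $y$ with at most $k$ edits, and fix one of its edits. With probability at least $1/3$, a trial recovers $x_v$ and $y_v$ for some node $v$ such that a part of $A$ containing this edit spans exactly $x_v$ and $y_v$.
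\end{lem}
\begin{proof}
We define \emph{aligned} nodes recursively, starting with the root. For an aligned node $u$, a part of $A$ with $e_u$ edits spans $x_u$ and $y_u$, and $e_u=\ed(x_u,y_u)$. If $u$ is at level $j<J$, it \emph{breaks} when the symbol of some unshared phrase of $x_u$ or $y_u$ is sampled. By Lemma \ref{lem:parse}, given the earlier levels,
\begin{equation}\label{eq:break}
\Pr[u\text{ breaks}]=O\big(e_u\lambda^2/(T\tau_j)\big).
\end{equation}
If $u$ does not break, then $A$ pairs the cuts of $x_u$ with those of $y_u$. In that case we call the children of $u$ aligned. Their numbers of edits sum to $e_u$.

\emph{Bounding the load.} For an aligned non-root node $u$ at level $j$, and a suitable constant $c_1$, define
\[
\cost(u)=\kappa_j\one[u\text{ breaks}]+c_1\lambda^2e_u+2g_j\one[h_j(x_u)\ne h_j(y_u)].
\]
Assume that \eqref{eq:gsize} holds for both strings. By Lemma \ref{lem:parse}, the last two terms bound the number of differing grammar items at $u$. If an aligned node $u$ does not break, then its index items differ only for intervals $Q$ that contain an edit, so at most $c_1\lambda^2e_u$ of them differ. If it does break, then it adds at most $\kappa_j$ to the load of its parent. By induction from the leaves, every aligned node $u$ that does not break satisfies
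\[
\load_i(u)\le Y(u):=c_1\lambda^2e_u+\sum_{u'}\cost(u')
\]
for every table $i$ greater than the level of $u$. Here $u'$ ranges over the aligned proper descendants of $u$.

By \eqref{eq:lsh} and \eqref{eq:break}, given the earlier levels,
\[
\E\cost(u')=e_{u'}\cdot O\big(\lambda^2K/T+\lambda^2+\lambda TD(k)\big)=e_{u'}\cdot O\big(K/(CJ^2)\big).
\]
The values $e_{u'}$ on each level sum to at most $e_u$. Hence $\E Y(u)=e_u\cdot O(K/(CJ))$, given the levels above $u$.

\emph{Following the edit.} Call an aligned node $u$ at level $j$ \emph{light} if $e_u<\tau_j$. The root is light, and no node at level $J$ that contains an edit is light. Starting at the root, follow the aligned nodes that contain our edit, until one of them is not light or breaks. Let $P$ be the set of light nodes visited, so that $|P|\le J$. By \eqref{eq:break} and the bound on $\E Y(u)$,
\[
\Pr[\text{some node of $P$ breaks}]=O(1/C),\qquad\E\sum_{u\in P}Y(u)/\kappa(u)=O(1/C).
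\]
For large $C$, with probability at least $0.9$, no node of $P$ breaks and this sum is at most $1/4$. The walk then ends at an aligned node $v$, at a level $j\ge1$, with $\ed(x_v,y_v)\ge\tau_j$. Since $h_j$ is independent of the tree, $h_j(x_v)\ne h_j(y_v)$ with probability at least $1/2$. All of these events therefore hold together with probability at least $0.4$.

When they hold, all grammar items of $x_v$ and $y_v$ lie in $\Delta_j$. The index items that locate $v$ also differ between the players. Indeed, each describes a pair of strings spanned by a part of $A$ that contains an edit, and such strings are unequal because $A$ is optimal. By Lemma \ref{lem:route}, each of these items fails to be alone in a given copy with probability at most $1/4+2g_j/\kappa_j\le1/2$. With high probability, all of them are decoded in some copy.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:exact}]
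Call a position of $x$ \emph{known} if it is $0$, $|x|$, or lies in or at an end of a substring recovered in some trial. Define known positions of $y$ in the same way. The referee can compute $\varphi$ of the prefix ending at any known position.

He builds a graph on the pairs of known positions. Every edit step between two such pairs whose letters he knows is an edge of cost $1$. There is an edge of cost $0$ from $(a,b)$ to $(a+m,b+m)$, for $m>0$, whenever $\varphi(x[a,a+m))=\varphi(y[b,b+m))$. He outputs a cheapest path from $(0,0)$ to $(|x|,|y|)$ if its cost is at most $k$. Otherwise he reports that $\ed(x,y)>k$.

With high probability all decoded items are genuine, and then every path is an alignment of the same cost. This gives correctness when $\ed(x,y)>k$. If $\ed(x,y)\le k$, fix an optimal alignment. By Lemma \ref{lem:found} and a union bound, $O(J)$ trials find all of its edits with probability at least $0.9$. Each edit is then an edge, and each maximal run of matches is an edge of cost $0$. So the output is optimal.

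There are $O(J)$ trials, $J$ tables per trial, and $\lambda$ copies per table. Each copy has $\kappa_0\le2kK$ buckets of $O(J\lambda)$ bits. The total is $O(kD(k)J^7\lambda^5)$ bits, as required.
\end{proof}

\section{Lower Bounds}\label{sec:lower}

For comparison, we record two consequences of known results and standard arguments. Neither is used in Section \ref{sec:upper}.

\subsection{Lower Bound for the Distortion}

\begin{prop}
If Theorem \ref{thm:embed} holds with a nondecreasing function $D'$ in place of $D$, then $D'(k)$ is at least the least distortion of an embedding of $(\{0,1\}^{\le k},\ed)$ into $\ell_1$.
\end{prop}
\begin{proof}
All distances in $\{0,1\}^{\le k}$ are at most $k$. So on this set $F$ does not expand, and it contracts by at most $D'(k)$.
\end{proof}

Krauthgamer and Rabani \cite{KrR} proved that this distortion is $\Omega(\log k)$. The preprint \cite{OAI} improves the bound to $2^{\Omega(\sqrt{\log k\log\log k})}$ for all large $k$, which matches Theorem \ref{thm:embed}.

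\subsection{Lower Bound for Exact Sketches}

\begin{prop}
For $1\le k\le n/2$, any sketch with the guarantee of Theorem \ref{thm:exact} over the alphabet $\{0,1\}$ has $\Omega(k\log(n/k))$ bits.
\end{prop}
\begin{proof}
Let $y=0^n$, and let $x$ range over the strings of length $n$ with exactly $k$ ones. An edit script determines $x$. For some setting of the public bits, the referee succeeds on at least $\frac23\binom nk$ of these strings, and they must all have different sketches.
\end{proof}

\end{document}
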